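# Rigidity of the chain operad of normalized cacti

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the mod $p$ chains on normalized cacti, regarded only as an operad, determine the $p$-adic homotopy type of the little 2-disks operad and lift uniquely to the $p$-complete sphere spectrum. From this we compute the homotopy automorphisms of the little 2-disks operad, in mod $p$ chain complexes and in $p$-complete spectra, in terms of the pro-$p$ Grothendieck–Teichmüller group.

## 1. Introduction

Graph models for the gluing of surfaces often behave better on chains than on spaces. The basic example is the space $\mathcal{C}act^1(r)$ of normalized cacti with $r$ lobes. It is a finite CW complex of dimension $r-1$, homotopy equivalent to the arity $r$ part of the little 2-disks operad $E_2$ [K05]. Insertion of normalized cacti is not associative, but it makes their cellular chains into a strict dg operad. This operad is a chain model for $E_2$ and acts on Hochschild cochains [K07, MS]. Basualdo Bonatto, Chettih, Linton, Raynor, Robertson and Wahl [BCLRRW] supplied the coherences that are missing on spaces, and obtained an $\infty$-operad of normalized cacti.

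One may ask what the operad of spaces knows that the operad of chains does not. The mod $p$ chain complex of a single space remembers only its homology. To recover the $p$-adic homotopy type by Mandell's theorem [Ma], one needs the diagonal with all its higher homotopies. We show that for cacti the diagonal is determined by the composition, so that $p$-adically nothing is lost.

For a commutative ring or ring spectrum $R$ and an operad $P$ in spaces, write $R[P]=R\otimes\Sigma^\infty_+P$. For an ordinary ring this is the operad of $R$-chains, and $R[E_2]$ is presented by the cellular chains on normalized cacti. We call $P$ *reduced* if $P(0)$ and $P(1)$ are contractible, and write $\widehat P$ for its $p$-profinite completion. All mapping spaces are derived. Maps of linear operads are taken over the commutative operad, which only removes the rescalings by units of $R$ (Remark 2.2).

**Theorem A** (Theorem 5.4). *Let $k$ be an algebraically closed field of characteristic $p$. Let $P$ be a reduced operad in spaces such that, for $r\ge1$, the space $P(r)$ is connected and $H_*(P(r);\mathbb F_p)$ is finite dimensional and zero in degrees $\ge r$. Then taking chains gives an equivalence*
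$$\operatorname{Map}(\widehat E_2,\widehat P)\xrightarrow{\ \simeq\ }\operatorname{Map}(k[E_2],k[P]).$$
*In particular, a reduced operad in spaces whose mod $p$ chain operad is equivalent to that of normalized cacti has the same $p$-completion as $E_2$.*

For dimension reasons, the hypothesis holds for every $\infty$-operad structure on the spaces $\mathcal Cact^1(r)$. Our second result says that the chain operad also determines the operad in spectra. It holds for little disks of every dimension. Let $\mathbb S$ be the sphere spectrum and $\mathbb S_p$ its $p$-completion.

**Theorem B** (Theorem 4.2). *Let $n\ge2$, and let $R\to R_0$ be one of the maps $\mathbb S_p\to\mathbb F_p$, $\mathbb Z_p\to\mathbb F_p$ or $\mathbb S\to\mathbb Z$. Let $Q$ be a reduced operad in perfect $R$-modules. Every equivalence $R_0[E_n]\simeq R_0\otimes_RQ$ lifts to an equivalence $R[E_n]\simeq Q$. The space of lifts is $n$-connected, and it is contractible for $n=2$.*

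Together these theorems determine the symmetries of the linearized operad. Write $\operatorname{Aut}_R(E_n)$ for the space of homotopy automorphisms of $R[E_n]$, and $\mathrm{GT}_p$ for Drinfeld's pro-$p$ Grothendieck–Teichmüller group [Dr].

**Theorem C** (Theorem 6.2). *For every prime $p$:*

1. *If $k$ is algebraically closed of characteristic $p$, then $\operatorname{Aut}_k(E_2)\simeq\operatorname{Aut}(\widehat E_2)$. Its group of components is $\mathrm{GT}_p$, and each component is a $K(\mathbb Z_p,1)$.*
2. *The spaces $\operatorname{Aut}_{\mathbb S_p}(E_2)$, $\operatorname{Aut}_{\mathbb Z_p}(E_2)$ and $\operatorname{Aut}_{\mathbb F_p}(E_2)$ are all equivalent to the free loop space of $\operatorname{Aut}(\widehat E_2)$. Their group of components is $\mathbb Z_p\rtimes\mathrm{GT}_p$, and each component is a $K(\mathbb Z_p,1)$.*
3. *The map $\operatorname{Aut}_{\mathbb S}(E_2)\to\operatorname{Aut}_{\mathbb Z}(E_2)$ is an equivalence.*

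The automorphisms of $E_2$ have been computed in several other settings. Fresse [Fr] treated the rationalized operad of spaces, and Horel [Ho] the profinite completion. See [BHR] for the framed operad and [BR] for higher genus. For the chain operad in characteristic zero the answer is Willwacher's theorem [Wi], which relies on formality and graph complexes. In characteristic $p$, Grothendieck–Teichmüller symmetries of the chains were used in [CH, BH] to prove formality in a range of degrees. To our knowledge, the full automorphism group was not known in characteristic $p$ or in spectra. Lifting results like Theorem B are known for the $E_\infty$-(co)algebra of (co)chains on a space [Ma, DAG, Yu, Ri], where the diagonal is part of the data.

All three theorems come from two estimates for a single functor $T$. By the delooping theorem of Ducoulombier and Turchin [DT], this functor controls deformations of maps out of $E_n$. The first estimate is an upper bound, valid for $n=2$, which comes from the dimension of normalized cacti. It improves under tensor products, and this forces the diagonal to be unique. Its model in characteristic zero is Willwacher's description of the deformation complex as a symmetric algebra on its connected part [Wi]. The second estimate is a lower bound, valid in characteristic $p$, which comes from the convergence of the Eilenberg–Moore spectral sequence. For $n=2$ the two bounds leave no degree in between, so the deformation complex of $\mathbb F_p[E_2]$ is acyclic (Theorem 3.5).

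The second estimate also settles a formality question. Tamarkin [Ta] proved that the chain operad is formal in characteristic zero. Using cacti, Salvatore [Sa] showed that in characteristic 2 it is not formal, even after forgetting the symmetric group actions. Moriya [Mo] proved the corresponding statement in characteristic 3 for the map $E_1\to E_2$.

**Theorem D** (Theorem A.1). *For every prime $p$, the operad $C_*(E_2;\mathbb F_p)$ is not formal as a planar dg operad.*

We do not prove analogues of Theorems A and C for $n\ge3$, or for surfaces of positive genus.

## 2. Preliminaries on operads

We use the language of $\infty$-categories [HTT, HA] and write $\mathcal S$ for spaces. Complexes are graded homologically, with $H^s=H_{-s}$. A ring is an $E_\infty$-ring spectrum, possibly discrete. An $n$-connected space is in particular nonempty.

### 2.1. Linear operads

Let $\mathcal O$ be the $\mathbb N$-colored operad of operads (see [BCLRRW, Section 2.3]), and let $\mathcal F$ be its symmetric monoidal envelope. The operads in a symmetric monoidal $\infty$-category $\mathcal V$ form the $\infty$-category
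$$\operatorname{Op}(\mathcal V)=\operatorname{Alg}_{\mathcal O}(\mathcal V)=\operatorname{Fun}^\otimes(\mathcal F,\mathcal V).$$
For $\mathcal V=\mathcal S$ this is the homotopy theory of one-colored topological operads. Limits and tensor products of operads are formed aritywise, and the tensor unit is the commutative operad $\mathrm{Com}$. We write $E_n$ for the little $n$-disks operad, with $E_n(0)=*$ and $n\geq 2$.

**Definition 2.1.** An *$R$-linear operad* is an operad $Q$ in $R$-modules together with an augmentation $Q\to R[\mathrm{Com}]$. Maps of $R$-linear operads are maps over $R[\mathrm{Com}]$. We write $\widetilde Q$ for the fiber of the augmentation, and call $Q$ *reduced* if $\widetilde Q(0)\simeq\widetilde Q(1)\simeq0$. The elements of augmentation one form an operad in spaces
$$Q^\circ=\Omega^\infty Q\times_{\Omega^\infty R[\mathrm{Com}]}\mathrm{Com}.$$

If $Q$ is reduced, then so is $Q^\circ$. For an operad $P$ in spaces, adjunction gives
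$$\operatorname{Map}(R[P],Q)\simeq\operatorname{Map}(P,Q^\circ).\tag{2.1}$$

**Remark 2.2.** An augmentation that is an equivalence in arity zero makes $R$ into the initial $Q$-algebra. It is therefore the same thing as an identification $Q(0)\simeq R$. So $\operatorname{Aut}_R(E_n)$ is the fiber of the map from the space of all operad automorphisms of $R[E_n]$ to $\mathrm{GL}_1(R)$. Rescaling provides a section of this map.

### 2.2. $p$-profinite spaces

A space is *$p$-finite* if it has finitely many components and finitely many nonzero homotopy groups, all of which are finite $p$-groups. A *$p$-profinite space* is a pro-object in $p$-finite spaces. Its cochain algebra is the colimit of the cochain algebras of its terms. The completion $X\mapsto\widehat X$ preserves mod $p$ cochains. It is left adjoint to the functor $\operatorname{Mat}$ that takes the limit of a pro-object.

**Theorem 2.3** ([Ma]; [DAG, Sections 2 and 3]). *Let $k$ be a field of characteristic $p$. The functor $C^*(-;k)$ takes limits of $p$-profinite spaces to colimits of $E_\infty$-$k$-algebras. If $k$ is algebraically closed, this functor is fully faithful.*

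The first statement follows from Dwyer's convergence theorem [Dw], since a finite $p$-group acts nilpotently on any $\mathbb F_p$-vector space. By the second statement, mod $p$ cohomology detects equivalences of $p$-profinite spaces.

Call a space *homologically finite* if its total mod $p$ homology is finite dimensional. Completion preserves finite products of such spaces, by the Künneth theorem. An operad $P$ of homologically finite spaces thus has a completion $\widehat P$, which is an operad in $p$-profinite spaces.

### 2.3. The delooping theorem

Let $A\subset\mathbb R^n$ be the exterior of the closed unit ball. For a finite set $S$, let $X_S$ be the disjoint union of $A$ and one open unit ball for each element of $S$. An embedding is *standard* if it has the form $x\mapsto ax+b$, with $a>0$, on each component. Let $\mathcal D$ be the topological category of the manifolds $X_S$ and standard embeddings.

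A morphism $X_S\to X_{S'}$ amounts to a pointed map $\alpha\colon S_+\to S'_+$ and a point of $\prod_{t\in S'_+}E_n(\alpha^{-1}(t))$. Presheaves on $\mathcal D$ are the same as infinitesimal bimodules over $E_n$ [AT]. In particular, an operad $Q$ under $E_n$ defines a presheaf $X_S\mapsto Q(S)$. The presheaf defined by $E_n$ itself is equivalent to the presheaf $E$ of standard embeddings into $\mathbb R^n$.

**Definition 2.4.** Let $\mathcal J=\mathcal D_{/E}$ be the $\infty$-category of elements of $E$. For a presheaf $F$ on $\mathcal J$, valued in spaces or complexes, set
$$T(F)=\lim_{\mathcal J^{op}}F.$$
We also apply $T$ to presheaves on $\mathcal D$, by pulling them back to $\mathcal J$.

For an operad $Q$ under $E_n$, the space $T(Q)$ is the derived space of infinitesimal bimodule maps $E_n\to Q$. It is based at the structure map.

**Theorem 2.5** (Ducoulombier–Turchin [DT], with [Du]). *Let $f\colon E_n\to Q$ be a map to a reduced operad in spaces. There is an equivalence of pointed spaces, natural in $(Q,f)$,*
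$$\Omega^{n+1}_f\operatorname{Map}(E_n,Q)\simeq T(Q).$$

Earlier cases are due to Dwyer–Hess [DH], Turchin [Tu] and Boavida de Brito–Weiss [BW]. We will use the theorem in the following relative form, obtained by taking fibers.

**Corollary 2.6.** *Let $Y\to Z$ be a map of reduced operads in spaces. Let $L$ be the space of lifts of a map $f\colon E_n\to Z$ to $Y$, and let $g\in L$. Then $\Omega_g^{n+1}L\simeq T(F)$. Here $F$ sends an object $x\in E_n(S)$ of $\mathcal J$ to the fiber of $Y(S)\to Z(S)$ over $f(x)$.*

Let $\mathcal U$ be the poset of images of standard embeddings $X_S\to\mathbb R^n$. There is an evident functor $\mathcal U\to\mathcal J$. The next lemma is a variant of [HA, Section 5.5.2].

**Lemma 2.7.** *The functor $\mathcal U\to\mathcal J$ is cofinal, and $\mathcal J$ is sifted.*

*Proof.* Taking the centers of the balls gives equivalences $\mathcal D(X_S,U)\simeq\operatorname{Conf}_S(U)$ and $E(X_S)\simeq\operatorname{Conf}_S(\mathbb R^n)$, natural in $U\in\mathcal U$.

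For a finite subset of $\mathbb R^n$, the poset of those $U\in\mathcal U$ that contain it is cofiltered. Indeed, one can take small balls around its points together with the exterior of a large ball. The Seifert–van Kampen theorem [HA, Theorem A.3.1] therefore gives
$$\operatorname*{colim}_{U\in\mathcal U}\mathcal D(X_S,U)\simeq E(X_S),\qquad \operatorname*{colim}_{U\in\mathcal U}\mathcal D(X_S,U)\times\mathcal D(X_{S'},U)\simeq E(X_S)\times E(X_{S'}).$$
The fibers of these two maps are the classifying spaces of the comma categories of $\mathcal U\to\mathcal J$ and of $\mathcal U\to\mathcal J\times\mathcal J$. So both functors are cofinal. It follows that the diagonal $\mathcal J\to\mathcal J\times\mathcal J$ is cofinal [HTT, Proposition 4.1.1.3]. $\square$

## 3. Two estimates for the functor $T$

In this section we bound the homology of $T$ from above when $n=2$, and from below in characteristic $p$. We then combine the two bounds.

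### 3.1. An upper bound from the dimension of cacti

Let $n=2$ and let $k$ be any field. The spaces $E_2(r)$ are connected, so the homotopy category of $\mathcal D$ is the category $\mathrm{Fin}_*$ of finite pointed sets. A presheaf of $k$-vector spaces on $\mathcal D$ is thus a presheaf $M$ on $\mathrm{Fin}_*$. We call it a *$\Gamma$-module*.

Write $M(r)$ for the value of $M$ on a set with $r$ non-base points, and $H^s(M)$ for $H^s(T(M))$. As in [AT], these groups are the higher Hochschild cohomology groups of Pirashvili [Pi].

**Lemma 3.1.** *Let $M$ and $M'$ be $\Gamma$-modules.*

1. *There is an equivalence $T(M\otimes M')\simeq T(M)\otimes T(M')$.*
2. *If $j\geq 0$ and $M(r)=0$ for all $r\le j$, then $H^s(M)=0$ for $s<j+2$.*

*Proof.* By Lemma 2.7,
$$T(M)=\lim_{\mathcal U^{op}}M(\pi_0U)=\operatorname{RHom}(k[K],M),\qquad K(S_+)=\operatorname*{colim}_{U\in\mathcal U}\,(\pi_0U)^S.$$
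Each $U\cup\{\infty\}$ is a disjoint union of open disks in $S^2$. Applying the Seifert–van Kampen theorem as before gives $K(S_+)\simeq(S^2)^S$, naturally in $S_+$.

Choose a finite pointed simplicial set $Y$ with $|Y|=S^2$. Then $K$ is the realization of the simplicial presheaf $\mathrm{Fin}_*(-,Y_\bullet)$. So $T(M)$ is the cochain complex of the cosimplicial vector space $M(Y_\bullet)$, and (1) is the Eilenberg–Zilber theorem.

For (2), let $K'\subset K$ be the subpresheaf of maps $S\to S^2$ whose image has at most $j$ non-base points. In simplicial degree $q$, it is the union of the representables $\mathrm{Fin}_*(-,Z_+)$ over the subsets $Z\subset Y_q\setminus\{*\}$ with $|Z|\le j$. This union is a homotopy colimit, because each map lies in a smallest such representable. Hence $\operatorname{RHom}(k[K'],M)=0$.

Filter $K(S_+)/K'(S_+)$ by the number $r\ge j+1$ of non-base points in the image. The filtration quotients are wedges of one-point compactifications $\operatorname{Conf}_r(\mathbb R^2)^+$. By Poincaré duality,
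$$\widetilde H_i(\operatorname{Conf}_r(\mathbb R^2)^+)\cong H^{2r-i}(\mathcal Cact^1(r)),$$
and this vanishes for $i\le r$ since $\dim\mathcal Cact^1(r)=r-1$. So the cofiber of $k[K']\to k[K]$ has homology only in degrees $\ge j+2$. Mapping it into $M$, which lies in degree zero, gives (2). $\square$

Let $Q$ be a reduced $k$-linear operad such that $\widetilde Q$ has homology only in positive degrees. Then $H_0Q=k[\mathrm{Com}]$, and composition with elements of $H_0Q$ makes each $H_j\widetilde Q$ into a $\Gamma$-module. Any map $k[E_2]\to Q$ induces this same structure.

**Definition 3.2.** Such an operad $Q$ is *thin* if $H^s(H_j\widetilde Q)=0$ whenever $s<j+2$.

**Corollary 3.3.**

1. *Let $P$ be a reduced operad of connected spaces with $H_j(P(r);k)=0$ for $j\ge r\ge1$. Then $k[P]$ is thin.*
2. *If $Q$ and $Q'$ are thin, then $H^s\big(H_j(\widetilde Q\otimes\widetilde Q')\big)=0$ for $s<j+4$, and $Q\otimes Q'$ is thin.*

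*Proof.* Part (1) is Lemma 3.1(2). The vanishing in (2) follows from Lemma 3.1(1) and the Künneth formula. Finally, the reduced homology of $Q\otimes Q'$ is the direct sum of the homologies of $\widetilde Q$, $\widetilde Q'$ and $\widetilde Q\otimes\widetilde Q'$, as a $\Gamma$-module. $\square$

### 3.2. A lower bound in characteristic $p$

**Lemma 3.4.** *Let $\mathcal I$ be a small sifted $\infty$-category and $X\colon\mathcal I^{op}\to\mathcal S$ a diagram of homologically finite spaces. For every $\mathbb F_p$-vector space $N$, the complex $\lim_{\mathcal I^{op}}C_*(X;N)$ has no homology in negative degrees.*

*Proof.* By finiteness, this complex is $\operatorname{Hom}(B,N)$ with $B=\operatorname{colim}_{\mathcal I}C^*(X;\mathbb F_p)$. A sifted colimit of $E_\infty$-algebras is computed on the underlying complexes. By Theorem 2.3, $B$ is therefore the cochain algebra of the $p$-profinite space $\lim\widehat X$. So $H^s(B)=0$ for $s<0$. $\square$

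**Theorem 3.5.** *Let $N$ be an $\mathbb F_p$-vector space. The complex $T(\widetilde C_*(E_n;N))$ has no homology in negative degrees. For $n=2$ it is acyclic.*

*Proof.* On $\mathcal J$, the presheaf $E_n$ has a tautological section. So $\widetilde C_*(E_n;N)$ is a retract of $C_*(E_n;N)$, and the first statement follows from Lemmas 2.7 and 3.4.

Now let $n=2$. The presheaf $\widetilde C_*(E_2;N)$ is the limit of its Postnikov tower, whose layers are $\Sigma^jH_j(E_2;N)$ for $j\ge1$. By Lemma 3.1(2), $T$ takes each layer to a complex with homology only in degrees $\le-2$. The same then holds for the limit. Combined with the first statement, this shows that the homology is zero. $\square$

## 4. Lifting the chain operad to spectra

We now lift maps out of $E_n$ along square-zero extensions of the ground ring. The obstructions lie in the complex of Theorem 3.5, shifted by $n+1$.

**Definition 4.1.** Let $R_0$ be a discrete ring. A map $R\to R_0$ is a *torsion thickening* if $R$ is the limit of a tower of square-zero extensions
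$$\cdots\to R_2\to R_1\to R_0$$
in which the fiber of each $R_{i+1}\to R_i$ has the form $\Sigma^dN$, where $d\ge0$ and $N$ is a discrete $R_0$-module killed by a prime.

For a perfect field $k$ of characteristic $p$, the map $W(k)\to k$ from the Witt vectors is a torsion thickening. So is $\mathbb S\to\mathbb Z$. To see this, recall that the Postnikov tower consists of square-zero extensions [HA, Section 7.4.1], and refine it using composition series of the stable stems, which are finite. The same argument applies to $\mathbb S_p\to\mathbb Z_p$, and more generally to the spherical Witt vectors $\mathbb S_{W(k)}\to W(k)$.

**Theorem 4.2.** *Let $R\to R_0$ be a torsion thickening. Let $Q$ be a reduced $R$-linear operad with each $Q(r)$ a perfect $R$-module, and let $\varphi\colon R_0[E_n]\to R_0\otimes_RQ$ be an equivalence. The space of maps $R[E_n]\to Q$ lifting $\varphi$ is $n$-connected, and it is contractible for $n=2$. Every such map is an equivalence.*

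Theorem B follows. For $\mathbb S_p\to\mathbb F_p$, apply the theorem first to $\mathbb Z_p\to\mathbb F_p$ and then to $\mathbb S_p\to\mathbb Z_p$.

*Proof.* For an $R$-algebra $B$, set
$$L(B)=\operatorname{Map}(B[E_n],B\otimes_RQ)\simeq\operatorname{Map}(E_n,(B\otimes_RQ)^\circ).$$
Since the $Q(r)$ are perfect, the functor $L$ preserves limits. In particular $L(R)=\lim_iL(R_i)$.

The ring $R_i$ has a finite filtration by $R_0$-modules. So base change to $R_0$ detects equivalences of $R_i$-modules, and every point of $L(R_i)$ over $\varphi$ is an equivalence. Perfect $R$-modules are the limits of their base changes to the $R_i$, so the same holds for $L(R)$.

Fix a point $\psi\in L(R_i)$ over $\varphi$, and let $\Sigma^dN$ be the fiber of $R_{i+1}\to R_i$. For $e\ge0$, let $D_e$ be the fiber over $\psi$ of the map
$$L(R_i\oplus\Sigma^eN)\to L(R_i),$$
where $R_i\oplus\Sigma^eN$ is the trivial square-zero extension. The zero section gives $D_e$ a base point, and $D_e\simeq\Omega D_{e+1}$.

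The ring $R_{i+1}$ is the pullback of two sections $R_i\to R_i\oplus\Sigma^{d+1}N$, namely the zero section and a derivation. This is a pullback of $R$-algebras over $R_i$. Hence the fiber of $L(R_{i+1})\to L(R_i)$ over $\psi$ is the space of paths between two points of $D_{d+1}$.

To compute $D_e$, use $\psi$ to identify $R_i\otimes_RQ$ with $R_i[E_n]$. Then $D_e$ is the space of lifts of the canonical map $E_n\to R_i[E_n]^\circ$ along
$$\big((R_i\oplus\Sigma^eN)[E_n]\big)^\circ\longrightarrow R_i[E_n]^\circ.$$
As a map of presheaves on $\mathcal D$, this is the projection from a product, with fiber $\Omega^\infty\Sigma^e\widetilde C_*(E_n;N)$. Corollary 2.6 gives
$$D_e\simeq\Omega^{n+1}D_{e+n+1}\simeq\Omega^\infty\Sigma^{e+n+1}T(\widetilde C_*(E_n;N)).$$
By Theorem 3.5, the space $D_{d+1}$ is $(n+1)$-connected, and it is contractible for $n=2$.

So the fiber of $L(R_{i+1})\to L(R_i)$ over $\psi$ is $n$-connected, and contractible for $n=2$. The spaces of lifts of $\varphi$ to the $R_i$ therefore form a tower of $n$-connected spaces, with transition maps that are surjective on $\pi_{n+1}$. By the Milnor sequence its limit is $n$-connected. For $n=2$ all of its terms are contractible. $\square$

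## 5. Recovering the diagonal

The goal of this section is to show that every linear map from $k[E_2]$ to a thin Hopf operad preserves the diagonal, in a unique way. Until Theorem 5.4, the field $k$ is arbitrary.

### 5.1. Maps into a tensor product

The augmentations define projections from $Q\otimes Q'$ to $Q$ and to $Q'$. They are far from exhibiting $Q\otimes Q'$ as a product, but maps out of $k[E_2]$ cannot detect the difference.

**Proposition 5.1.** *If $Q$ and $Q'$ are thin, then the projections induce an equivalence*
$$\operatorname{Map}(k[E_2],Q\otimes Q')\longrightarrow\operatorname{Map}(k[E_2],Q)\times\operatorname{Map}(k[E_2],Q').$$

*Proof.* Fix a point $(\varphi,\varphi')$ of the target. By (2.1), the fiber over this point is the space of sections of
$$Y=E_2\times_{Q^\circ\times Q'^\circ}(Q\otimes Q')^\circ\longrightarrow E_2.$$
The diagonal of $E_2$ followed by $\varphi\otimes\varphi'$ gives one section, which we take as base point. We must show that the space of sections $\operatorname{Sec}(Y)$ is contractible.

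Translation by this section identifies each fiber of $Y(r)\to E_2(r)$ with $\Omega^\infty(\widetilde Q(r)\otimes\widetilde Q'(r))$. This space is simply connected, and it is contractible for $r\le1$. A morphism of $\mathcal J$ acts on the fibers by composition with elements of the form $\varphi(x)\otimes\varphi'(x)$. These elements represent the canonical generator of $H_0(Q\otimes Q')$. Hence the $j$th homotopy groups of the fibers form the presheaf on $\mathcal J$ defined by the $\Gamma$-module
$$M_j=H_j(\widetilde Q\otimes\widetilde Q').$$

Operads in spaces are the functors $\mathcal O^\otimes\to\mathcal S$ that satisfy the Segal condition [H A, Section 2.4.2]. We can therefore work in the $\infty$-topos of all such functors over $E_2$. Fiberwise truncations and loop objects preserve the Segal condition. So do deloopings of pointed Eilenberg–MacLane objects, which exist by [HTT, Section 7.2.2]. In each case the condition can be checked on the homotopy groups of the fibers.

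Let $Y_j\to E_2$ be the fiberwise $j$-truncation of $Y$. Then $Y_1=E_2$ and $\operatorname{Sec}(Y)=\lim_j\operatorname{Sec}(Y_j)$. For $j\ge2$, let $K_j$ be the pullback of $Y_j\to Y_{j-1}$ along the base section. It is a pointed object over $E_2$ with fibers $K(M_j(r),j)$, and $\operatorname{Sec}(K_j)$ is the fiber of $\operatorname{Sec}(Y_j)\to\operatorname{Sec}(Y_{j-1})$ over the base point.

The threefold fiberwise delooping $K_j'$ of $K_j$ is again a reduced operad. By Corollary 2.6,
$$\operatorname{Sec}(K_j)\simeq\Omega^3\operatorname{Sec}(K'_j)\simeq\Omega^\infty\Sigma^{j+3}T(M_j).$$
Thus $\pi_i\operatorname{Sec}(K_j)=H^{j+3-i}(M_j)$, which vanishes for all $i\ge0$ by Corollary 3.3(2). By induction every $\operatorname{Sec}(Y_j)$ is contractible, and so is their limit. $\square$

### 5.2. Maps of Hopf operads

Write $\operatorname{coCAlg}(\mathcal C)$ for the $\infty$-category of cocommutative coalgebras in a symmetric monoidal $\infty$-category $\mathcal C$.

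**Lemma 5.2.** *Suppose that the unit of $\mathcal C$ is terminal. Let $C$ and $D$ be cocommutative coalgebras such that the projections induce equivalences*
$$\operatorname{Map}_{\mathcal C}(C,D^{\otimes m})\simeq\operatorname{Map}_{\mathcal C}(C,D)^m$$
*for all $m\ge0$. Then $\operatorname{Map}_{\operatorname{coCAlg}(\mathcal C)}(C,D)\to\operatorname{Map}_{\mathcal C}(C,D)$ is an equivalence.*

*Proof.* Put $\mathcal A=\mathcal C^{op}$. The $\infty$-operad $\mathcal A^\otimes$ is unital. By [HA, Proposition 2.4.3.9], the identity of $\mathcal A$ extends to a map $\mathcal A^\otimes\to\mathcal A^\sqcup$ to the cocartesian $\infty$-operad. By the same proposition, commutative algebras in $\mathcal A^\sqcup$ are the same as objects of $\mathcal A$.

Commutative algebras in an $\infty$-operad are sections of its projection to $\mathrm{Fin}_*$. By the end formula for natural transformations, the space of algebra maps $D\to C$ is a limit over the twisted arrow category of $\mathrm{Fin}_*$. Its terms are products of spaces of operations $\operatorname{Mul}(D,\dots,D;C)$.

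By hypothesis, $\mathcal A^\otimes\to\mathcal A^\sqcup$ is an equivalence on each of these spaces of operations. It is therefore an equivalence on the spaces of algebra maps from $D$ to $C$. $\square$

A *Hopf operad* is an operad in $\operatorname{coCAlg}(\mathrm{Mod}_k)$. For an operad $P$ in spaces, the diagonal makes $k[P]$ a Hopf operad.

**Theorem 5.3.** *Let $P$ be a reduced operad in spaces such that $k[P]$ is thin. Then the forgetful map*
$$\operatorname{Map}_{\mathrm{Hopf}}(k[E_2],k[P])\longrightarrow\operatorname{Map}(k[E_2],k[P])$$
*is an equivalence.*

*Proof.* The construction $\operatorname{Fun}^\otimes$, with the pointwise tensor product, is an internal hom for symmetric monoidal $\infty$-categories [GGN]. Also $\operatorname{coCAlg}(-)=\operatorname{Fun}^\otimes(\mathrm{Fin}^{op},-)$. Exchanging the two variables gives
$$\operatorname{Op}(\operatorname{coCAlg}(\mathrm{Mod}_k))\simeq\operatorname{coCAlg}(\operatorname{Op}(\mathrm{Mod}_k)).$$
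The counit of a coalgebra is an augmentation. So the right-hand side is also $\operatorname{coCAlg}(\mathcal C)$, where $\mathcal C$ is the $\infty$-category of $k$-linear operads. The unit of $\mathcal C$ is terminal.

All tensor powers of $k[P]$ are thin, by Corollary 3.3. Proposition 5.1 and induction on $m$ then give the hypothesis of Lemma 5.2 for $C=k[E_2]$ and $D=k[P]$. $\square$

**Theorem 5.4.** *Let $k$ be algebraically closed of characteristic $p$. Let $P$ be a reduced operad of connected, homologically finite spaces with $H_j(P(r);\mathbb F_p)=0$ for $j\ge r\ge1$. Then taking chains gives an equivalence*
$$\operatorname{Map}(\widehat E_2,\widehat P)\simeq\operatorname{Map}(k[E_2],k[P]).$$
*If $P$ is any reduced operad in spaces with $\mathbb F_p[P]\simeq\mathbb F_p[E_2]$, then $\widehat P\simeq\widehat E_2$.*

*Proof.* By Theorem 2.3, the functor $C^*(-;k)$ is fully faithful on $p$-profinite spaces and takes finite products to tensor products. It therefore induces a fully faithful functor from operads in $p$-profinite spaces to operads in $\operatorname{CAlg}_k^{op}$.

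On perfect complexes, linear duality identifies cocommutative coalgebras with the opposite of commutative algebras. Hence
$$\operatorname{Map}(\widehat E_2,\widehat P)\simeq\operatorname{Map}_{\mathrm{Hopf}}(k[E_2],k[P]).$$
The first statement now follows from Corollary 3.3(1) and Theorem 5.3.

If $\mathbb F_p[P]\simeq\mathbb F_p[E_2]$, then $P$ satisfies the hypotheses of the first statement. The resulting equivalence $k[E_2]\to k[P]$ is thus induced by a map $\widehat E_2\to\widehat P$. This map is an isomorphism on cohomology, so it is an equivalence. $\square$

## 6. Automorphisms of the chain operad of cacti

Let $\widehat F_2$ be the free pro-$p$ group on two generators, and let $\widehat{PB}_r$ be the pro-$p$ completion of the pure braid group. Drinfeld [Dr, Section 4] considers the pairs
$$(\lambda,f)\in(1+2\mathbb Z_p)\times[\widehat F_2,\widehat F_2]$$
for which the braiding $\sigma^\lambda$, together with the associator modified by $f$, satisfies the pentagon and hexagon axioms. These pairs form a monoid, with the composition law of the endomorphisms that they induce on parenthesized braids. Its group of units is $\mathrm{GT}_p$.

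The following is the pro-$p$ version of Horel's theorem [Ho]. We include the argument since that paper treats the full profinite completion.

**Proposition 6.1.** *There is an isomorphism $\pi_0\operatorname{Aut}(\widehat E_2)\cong\mathrm{GT}_p$. Each component is a $K(\mathbb Z_p,1)$, and $\mathrm{GT}_p$ acts on $\pi_1$ through $\lambda$.*

*Proof.* The space $E_2(r)$ is a $K(PB_r,1)$, and $PB_r$ has the same mod $p$ cohomology as its pro-$p$ completion [LS]. So $\operatorname{Mat}\widehat E_2(r)$ is a $K(\widehat{PB}_r,1)$. Thus
$$\operatorname{End}(\widehat E_2)=\operatorname{Map}(E_2,\operatorname{Mat}\widehat E_2)$$
is the groupoid of $E_2$-algebra structures on the color of an operad in groupoids.

By the coherence theorem for braided monoidal structures ([JS]; [Fr, Chapter I.6]), such a structure consists of a product $m$, a unit with its constraints, an associator $a$ and a braiding $c$. These satisfy the triangle, pentagon and hexagon axioms. An isomorphism of structures is a morphism between the products that is compatible with $a$ and $c$.

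The unit and its constraints are unique, because the operad is reduced. Up to isomorphism, $m$ is the standard product. Then $c=\sigma^\lambda$ with $\lambda\in1+2\mathbb Z_p$, and $a$ differs from the standard associator by an element $f\in\widehat{PB}_3\cong\widehat F_2\times\mathbb Z_p$.

The triangle axiom and its two standard consequences say that $f$ becomes trivial when any one strand is deleted. Equivalently, $f\in[\widehat F_2,\widehat F_2]$. The remaining axioms are Drinfeld's equations.

A morphism $m\to m$ has the form $\sigma^{2\nu}$ with $\nu\in\mathbb Z_p$. It conjugates $a$ by the $\nu$th power of the full twist on three strands, which is central, and it commutes with $c$. So it fixes $(\lambda,f)$.

It follows that $\pi_0\operatorname{End}(\widehat E_2)$ is Drinfeld's monoid. It also follows that evaluation at $m$ identifies $\pi_1$ with $\pi_1\operatorname{Mat}\widehat E_2(2)=\mathbb Z_p$. The pair $(\lambda,f)$ acts on this group as multiplication by $\lambda$. $\square$

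**Theorem 6.2.** *Let $k$ be algebraically closed of characteristic $p$, and let $\mathcal L$ denote the free loop space. There are equivalences of groups in spaces:*

1. $\operatorname{Aut}_{\mathbb S_{W(k)}}(E_2)\simeq\operatorname{Aut}_{W(k)}(E_2)\simeq\operatorname{Aut}_k(E_2)\simeq\operatorname{Aut}(\widehat E_2)$;
2. $\operatorname{Aut}_{\mathbb S_p}(E_2)\simeq\operatorname{Aut}_{\mathbb Z_p}(E_2)\simeq\operatorname{Aut}_{\mathbb F_p}(E_2)\simeq\mathcal L\operatorname{Aut}(\widehat E_2)$;
3. $\operatorname{Aut}_{\mathbb S}(E_2)\simeq\operatorname{Aut}_{\mathbb Z}(E_2)$.

*The group of components is $\mathrm{GT}_p$ in (1), and it is $\mathbb Z_p\rtimes\mathrm{GT}_p$ in (2), with action through $\lambda$. In both cases each component is a $K(\mathbb Z_p,1)$.*

*Proof.* Every change of ring in the statement is a torsion thickening $R\to R_0$. By Theorem 4.2 with $Q=R[E_2]$, the map $\operatorname{Aut}_R(E_2)\to\operatorname{Aut}_{R_0}(E_2)$ has contractible fibers. This proves (3) and the first two equivalences in each of (1) and (2). The last equivalence in (1) is Theorem 5.4 with $P=E_2$.

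For the last equivalence in (2), let $\mathbb Z$ act on $\overline{\mathbb F}_p$ by the Frobenius. The Artin–Schreier sequence gives $\mathbb F_p\simeq\overline{\mathbb F}_p^{\,h\mathbb Z}$. The functor $L$ from the proof of Theorem 4.2 preserves limits, so
$$\operatorname{End}_{\mathbb F_p}(E_2)\simeq\operatorname{End}_{\overline{\mathbb F}_p}(E_2)^{h\mathbb Z}.$$
The equivalence $\operatorname{End}(\widehat E_2)\to\operatorname{End}_{\overline{\mathbb F}_p}(E_2)$ factors through $\operatorname{End}_{\mathbb F_p}(E_2)$, since cochains are defined over $\mathbb F_p$. It is therefore equivariant for the trivial action on its source. Hence $\operatorname{End}_{\mathbb F_p}(E_2)\simeq\mathcal L\operatorname{End}(\widehat E_2)$ as monoids, and we restrict to invertible components.

For any group $G$ in spaces, $\mathcal LG\simeq\Omega G\rtimes G$. The homotopy groups can now be read off from Proposition 6.1. $\square$

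## Appendix A. Planar non-formality

A *planar* operad is an operad without symmetric group actions. It is *formal* if it is connected to its homology by a zig-zag of quasi-isomorphisms of planar dg operads. In this appendix we discard arity zero when speaking of formality, which makes the following statement stronger.

**Theorem A.1.** *For every prime $p$, the planar dg operad $C_*(E_2;\mathbb F_p)$ is not formal.*

*Proof.* As a model for $E_2$ we take the nerve $K$ of the operad of colored braids [Fr, Chapter I.5]. It has $K(0)=K(1)=*$ and contains the associative operad. The product and unit make $r\mapsto K(r)$ into a pointed cosimplicial space $K^\bullet$. Put $O=C_*(K;\mathbb F_p)$ and $H=H_*(O)$.

Let $A_\infty$ be the planar operad freely generated by operations $m_r$ of degree $r-2$, for $r\ge2$, with the usual differential. For a map $\phi\colon A_\infty\to W$ of planar dg operads, the derivations along $\phi$ form a complex
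$$\operatorname{Def}(\phi)=\prod_{r\ge2}\Sigma^{2-r}W(r).$$
Evaluation at $m_2$ is a chain map $\operatorname{Def}(\phi)\to W(2)$. The filtration by arity is complete, so a quasi-isomorphism $W\to W'$ induces a quasi-isomorphism of derivation complexes. This is compatible with evaluation.

Let $\phi_O\colon A_\infty\to O$ be the strict multiplication. Its derivation complex is the part $r\geq2$ of the product total complex of $C_*(K^\bullet;\mathbb F_p)$, shifted by two. The base point splits it as
$$\operatorname{Def}(\phi_O)=\Sigma^2\operatorname{Tot}\widetilde C_*(K^\bullet;\mathbb F_p)\ \oplus\ D.$$
Here $D$ comes from the constant cosimplicial object, and it evaluates into degree zero of $O(2)$. By Lemma 3.4 with $\mathcal I=\Delta^{op}$, the first summand has no homology below degree 2. Hence evaluation
$$H_1(\operatorname{Def}(\phi_O))\to H_1(O(2))\tag{A.1}$$
is zero.

Suppose that $O$ is formal. Then there are quasi-isomorphisms $O\leftarrow W\to H$, with the left one surjective. Since $A_\infty$ is cofibrant, $\phi_O$ lifts to $W$. This gives a map $\phi_H\colon A_\infty\to H$ for which $\phi_H(m_2)$ generates $H_0(E_2(2);\mathbb F_p)$.

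The group $SO(2)$ acts on $E_2$ by operad automorphisms. Its fundamental class is primitive, so it acts on $H$ by a derivation $\delta$ of degree one. Thus $\delta\circ\phi_H$ is a cycle of degree one in $\operatorname{Def}(\phi_H)$.

The orbit map $SO(2)\to E_2(2)$ is a homotopy equivalence, so $\delta\phi_H(m_2)\neq0$. Transporting this class along the two quasi-isomorphisms shows that (A.1) is nonzero, which is a contradiction. $\square$
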